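\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\mathop{\mathrm{TV}}\nolimits}
\newcommand{\BV}{\mathop{\mathrm{BV}}\nolimits}
\newcommand{\Ex}{\mathop{\mathbf{Ex}}\nolimits}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\lmin}{\underline\ell}
\newcommand{\lmax}{\overline\ell}
\newcommand{\mtot}{m_{\rm tot}}
\renewcommand{\le}{\leqslant}
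\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Global periodic solutions in gas dynamics]{Global periodic solutions of the full Euler equations in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3\times3$ system of gas dynamics has a global entropy solution for every periodic datum with small total variation $\e$ per period. The variation stays of order $\e$ for all times, and shocks disappear as $t\to+\infty$. Existence was previously known up to times of order $\e^{-2}$. The proof uses two local-in-time functionals, which measure the concentration of sound waves and allow us to charge the creation of entropy waves to the production of physical entropy.
\end{abstract}

\maketitle

\section{Introduction}

Consider the Euler equations of gas dynamics in Lagrangian coordinates
\begin{equation}\label{eq:euler}
 v_t-u_x=0,\qquad u_t+p_x=0,\qquad E_t+(pu)_x=0,
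\end{equation}
for the unknown $U=(v,u,E)\colon[0,+\infty)\times\T\to\Omega$, where $\T=\R/\Z$, with initial datum
\begin{equation}\label{eq:datum}
 U|_{t=0}=U_0.
\end{equation}
Here $E=e+u^2/2$, the internal energy $e=e(v,S)$ is a smooth function of specific volume and entropy, and $p=-e_v$. On the open set of states $\Omega$ we assume
\begin{equation*}
 e_S>0,\qquad p_v<0,\qquad p_{vv}>0,
\end{equation*}
as is the case for every polytropic gas.\footnote{The period is normalized by scaling. For the equivalence with the Eulerian formulation, see \cite{Wagner}.} The characteristic speeds are $-c,0,c$, with $c=\sqrt{-p_v}$. By an \emph{entropy solution} we mean a weak solution which is Lipschitz in time with values in $L^1(\T)$, has bounded variation in $x$ uniformly in $t$, and satisfies $S_t\ge0$ in distributions.

Our goal is the following result, whose precise form is given in Theorems~\ref{thm:global} and~\ref{thm:asymptotic}.

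\begin{theorem*}
Let $U_0$ be periodic, with small total variation $\e$ per period. Then:
\begin{enumerate}[(i)]
\item \underline{Global existence}: \eqref{eq:euler}--\eqref{eq:datum} has an entropy solution for all $t\ge0$, with variation $O(\e)$ per period.
\item \underline{Entropy waves}: the variation of $S$ never exceeds its initial value by more than $O(\e^3)$.
\item \underline{Sound waves}: the variation of $u$ and $p$ decays like $1/t$, down to a level set by the entropy.
\item \underline{Extinction of shocks}: as $t\to+\infty$, the solution approaches the set of solutions with Lipschitz continuous velocity and pressure.
\end{enumerate}
\end{theorem*}

\subsection{The basic problem: waves which never stop interacting}

On the line, $\BV$ estimates come from interaction functionals, starting with Glimm's \cite{Glimm}. These rely on the fact that two waves of different families cross only once. On the circle they cross at every turn, and the total amount of interaction need not be finite.

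For genuinely nonlinear $2\times2$ systems, Glimm and Lax \cite{GL} found a substitute: rarefactions spread, and the variation per period decays like $1/t$ (see also \cite{BCM}). With three equations waves can resonate \cite{MR}, and for some systems resonance amplifies the variation by arbitrarily large factors \cite{JMR}. For \eqref{eq:euler}, Temple and Young \cite{TY96} treated data of large variation and small amplitude on finite time intervals. Qu and Xin \cite{QX} proved that periodic solutions exist up to times of order $\e^{-2}$. To our knowledge this is the best previous result, and global existence has remained open since \cite{GL}.

Decay to a constant cannot be expected, because \eqref{eq:euler} has shock-free solutions which are periodic in space and time \cite{TY23}. Computations for the weakly nonlinear model \cite{MRS,SR} suggest instead that solutions lose their shocks and approach non-breaking waves. Point (iv) proves a statement of this kind for the full system.

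\subsection{The change of entropy dissipation}

Let $\cA$ be the variation of the sound waves. Reflection on entropy waves increases it, and spreading decreases it. Heuristically,
\[
 \dot\cA\lesssim \TV(S)\,\cA-\cA^2 ,
\]
so $\cA=O(\e)$ as long as $\TV(S)=O(\e)$. However, an entropy wave is created whenever a shock changes its strength, and it has no mechanism of decay. The amount created is essentially the total change, across interactions, of the sum $\cD$ of the cubes of the shock strengths. For scalar equations this quantity was studied by Caravenna \cite{Car}. Here it can be of order $\e^3$ on each time interval of length $1/\e$, and these contributions must be summed.

The second law of thermodynamics gives only $\int_0^\infty\cD\,dt=O(\e^2)$. A short-lived shock contributes little to this integral, but it leaves behind an entropy wave of full size. So the real task is to show that most shocks live long.

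\subsection{Why are local-in-time functionals needed?}

A shock can be destroyed quickly only by a concentrated rarefaction. Since rarefactions spread, a concentrated one must be the recent reflection of another concentrated wave, and reflection has a small coefficient. A concentrated compression, in turn, either meets a concentrated rarefaction or becomes a lasting shock. We express these facts as two inequalities for functionals $\cP$ and $\cN$, which measure the concentration of rarefactions and compressions. The first inequality runs forward in time and the second backward. Together they can be summed.

Approximate solutions may carry fine oscillations which do not spread, so we pass to the limit and restart after each time interval of length $\sim1/\e$. The information handed to the next interval must then be a function of the exact $\BV$ profile alone. This point of view is taken from Baitenov and Modena \cite{BM1,BM2}, who construct a functional with this property for the change of wave speed on the line. Our functionals are different, and no result of theirs is used.

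The spreading estimate in Section~\ref{s:cells} follows the ideas of \cite{GL} and \cite[Chapter 10]{Bressan}, and its use against resonant reflection goes back to \cite{QX}. The scheme of Section~\ref{s:scheme} is a variant of front tracking with a simplified Riemann solver \cite[Chapter 7]{Bressan}. The new ingredients are the two functionals and the inequalities between them.

\subsection{Structure of the paper and notations}

Section~\ref{s:statements} contains the definitions and the precise statements. Section~\ref{s:excess} lists some elementary properties of the functionals, and Section~\ref{s:scheme} constructs approximate solutions. The main estimates are in Section~\ref{s:cells}. They are passed to the limit in Section~\ref{s:step} and iterated in Section~\ref{s:global}.

We write:
\begin{itemize}
\item $\TV$ for the total variation on $\T$ (profiles are taken right continuous);
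\item $[f]$ for a jump or an increment, right value minus left value;
\item $f^\pm$ for the positive and negative parts of a number or a measure;
\item $\|\cdot\|_3$ for the $\ell^3$ norm of a finite sequence;
\item $C$ and $O(1)$ for constants depending only on $e$ and on a fixed compact set $\cK\subset\Omega$. A constant which also depends on the parameter $K$ below is written $C_K$.
\end{itemize}

\section{Definition of the functionals and rigorous statements}\label{s:statements}

\subsection{The excess}

\begin{definition}
Let $\mu$ be a finite signed measure on an interval, and let $L\ge0$. The \emph{excess} of $\mu$ over the density $L$ is
\[
 \Ex_L(\mu)=\sup\Big(\sum_i\big((\mu(I_i)-L|I_i|)^+\big)^3\Big)^{1/3}.
\]
The supremum runs over finite families of disjoint subintervals $I_i$, single points included. For a measure on $\T$, we use all families contained in a half-open interval of length one.
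\end{definition}

\subsection{The functionals $\cP$ and $\cN$}

Fix a state $\bar U$ in a small compact neighborhood of $\cK$, and let a bar denote evaluation at $\bar U$. All profiles take values in a ball around $\bar U$ of fixed small radius. In this ball $(u,p,S)$ are coordinates and $\bar c/2<c<2\bar c$. Put
\[
 w_1=\tfrac12(u-p/\bar c),\qquad w_3=\tfrac12(u+p/\bar c),\qquad \cA(U)=\TV(w_1)+\TV(w_3).
\]
We use a large constant $K$, and a parameter $a>0$ which is small depending on $K$. Set
\begin{equation}\label{eq:param}
 T=\frac Ka,\qquad L=\frac a{16}=\frac K{16T},\qquad \Lambda=\frac{K^3}T,\qquad \theta=K^{-9}.
\end{equation}
In particular we may assume $T\ge1$ and $a\le\theta$.

\begin{definition}
For a $\BV$ profile $U$ on $\T$, define
\begin{gather*}
 \cP(U)=\max_{i=1,3}\Ex_L\big((\partial_xw_i)^+\big),\qquad
 \cN(U)=\max_{i=1,3}\Ex_L(-\partial_xw_i),\\
 \cD(U)=\sum_{x\in\T}\big(|[u](x)|+|[p](x)|\big)^3 .
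\end{gather*}
We say that $U$ \emph{has size $a$} if $\int_\T U\,dx=\bar U$, $\cA(U)\le a$ and $\TV(S)\le\theta/T=K^{-10}a$.
\end{definition}

Notice that $\cP,\cN\le\cA$, and that a profile of size $a$ satisfies $|U-\bar U|\le Ca$.

\subsection{The one-step estimate}

\begin{theorem}[One step]\label{thm:step}
Let $K$ be large enough, and let $a$ be small enough depending on $K$. If $U_0$ has size $a$, then \eqref{eq:euler}--\eqref{eq:datum} has an entropy solution on $[0,T]$ with $\TV(U(t))\le Ca$, such that, for $X:=\cP(U_0)+\cN(U(T))$,
\begin{align}
 \cP(U(T))&\le K^{-3}X,\label{eq:P}\\
 \cN(U_0)&\le K^2\big(\cP(U_0)+\cD(U(\tau))^{1/3}\big)+K^{-3}X\quad\text{for all }\tau\in[T/2,T],\label{eq:N}\\
 \cA(U(T))&\le a/2.\label{eq:A}
\end{align}
Moreover, for all $t\in[0,T]$ and all $x,y$,
\begin{gather}
 \TV(S(t))\le\TV(S_0)+C_KX^3,\label{eq:S}\\
 |u(t,x)-u(t,y)|+|p(t,x)-p(t,y)|\le C_K(a|x-y|+X).\label{eq:lip}
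\end{gather}
\end{theorem}

\noindent The proof occupies Sections~\ref{s:scheme}--\ref{s:step}.

\subsection{Global existence and large time behavior}

\begin{theorem}[Global existence]\label{thm:global}
There are $\e_0,C>0$ with the following property. If $U_0\in\BV(\T;\cK)$ and $\e:=\TV(U_0)\le\e_0$, then \eqref{eq:euler}--\eqref{eq:datum} has an entropy solution on $[0,+\infty)$. With $\kappa:=\TV(S_0)+\e^3$, it satisfies for all $t>0$
\begin{gather*}
 \TV(U(t))\le C\e,\qquad \TV(S(t))\le\TV(S_0)+C\e^3,\\
 \TV(u(t))+\TV(p(t))\le C(t^{-1}+\kappa).
\end{gather*}
\end{theorem}

\begin{theorem}[Extinction of shocks]\label{thm:asymptotic}
For the solution of Theorem~\ref{thm:global}, $S(t)$ converges in $L^1(\T)$ to a $\BV$ function $S_\infty$, and
\[
 \lim_{t\to+\infty}\ \sup_{x,y}\Big(|u(t,x)-u(t,y)|+|p(t,x)-p(t,y)|-C\kappa|x-y|\Big)=0.
\]
Every sequence $t_n\to+\infty$ has a subsequence along which $U(t_n+\cdot)$ converges in $C_{\rm loc}(\R;L^1(\T))$. The limit is a solution on $\R\times\T$ with entropy $S_\infty(x)$ and with $u,p$ Lipschitz in $(t,x)$.
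\end{theorem}

\noindent Both proofs are given in Section~\ref{s:global}. We make no claim about data which are small only in $L^\infty$, nor about which shock-free solutions occur as limits.

\section{Properties of the excess}\label{s:excess}

Minkowski's inequality gives $\Ex_{L+L'}(\mu+\mu')\le\Ex_L(\mu)+\Ex_{L'}(\mu')$. Likewise, if an interval is cut into pieces, the excess on the whole is at most the sum of the excesses on the pieces. We need two more facts.

\begin{lemma}\label{lem:excess}
Let $\mu\ge0$.
\begin{enumerate}[(a)]
\item Let $I_i$ be closed intervals with disjoint interiors (within one period, in the case of $\T$).Let $\mu_i\ge0$ be carried by $I_i$, with $\sum_i\mu_i\le\mu$. Then $\mu_i(I_i)\le L|I_i|+y_i$, where $\|y\|_3\le3\Ex_L(\mu)$.
\item Divide the domain into $N$ intervals of length $\Delta$, and let $\tilde\mu$ be obtained by moving the mass of each to its right endpoint. Then $\Ex_L(\tilde\mu)\le\Ex_L(\mu)+L\Delta N^{1/3}$.
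\end{enumerate}
\end{lemma}

\begin{proof}
(a) The interiors contribute at most $\Ex_L(\mu)$. For the left endpoints $x_i$,
\[
\sum_i\mu_i(\{x_i\})^3\le\sum_x\mu(\{x\})^3\le\Ex_L(\mu)^3,
\]
and the same holds for the right endpoints.

(b) We have $\tilde\mu(I)=\mu(I')$, where $I'$ is the union of the pieces whose right endpoint lies in $I$. Here $|I'|\le|I|+\Delta$. Disjoint $I$ give disjoint $I'$, and at most $N$ of these are nonempty.
\end{proof}

\section{Approximate solutions}\label{s:scheme}

\subsection{Elementary waves}

Let $h(p,S)=\int_{\bar p}^pc(p',S)^{-1}dp'$ and $q=(h,S)$. Then $p_h=c$, and $\gamma:=c_h(\bar q)>0$ because $p_{vv}>0$. We parametrize sound waves by the jump of $u$. If a wave of strength $\sigma$ runs into the state $(u,q)$, the state behind it is $(u+\sigma,W_\sigma q)$ for the third family, and $(u-\sigma,W_\sigma q)$ for the first. Shocks have $\sigma>0$ and rarefactions have $\sigma<0$. The classical theory of weak shocks (see \cite[Chapter 8]{Dafermos} or \cite[Chapter 18]{Smoller}) gives
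\begin{equation}\label{eq:W}
 W_\sigma q=q+(\sigma,0)+(\sigma^+)^3G(\sigma,q),
\end{equation}
where $G$ is smooth and its second component is positive.

\subsection{The scheme}

Let $U_0$ have size $a$. For a large integer $N$, put $\Delta=T/N$, $t_k=k\Delta$ and $\nu=\Delta^2$. The approximate solution $U^N$ starts from $U_0^N(x)=U_0(\lfloor Nx\rfloor/N)$. It is piecewise constant, with two kinds of fronts.
\begin{itemize}
\item An \emph{acoustic front} is a shock, or a rarefaction with $|\sigma|\le\nu$. The modulus of its speed lies strictly between the values of $c$ on its two sides. For a shock, the speed is within $\nu$ of the exact one.
\item A \emph{stationary front} has speed zero and $[u]=0$. We write $\beta=[S]$, and call $\delta=[p]$ its \emph{defect}. It is an exact contact discontinuity when $\delta=0$.
\end{itemize}
As usual, the freedom in the speeds is used to ensure that only two fronts meet at any point, and never at a time $t_k$. There are four kinds of events.

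\smallskip
(A) \emph{Restart.} At $t=0$ we solve all Riemann problems. At $t_1,\dots,t_N$ we solve those at the stationary fronts, which resets all defects to zero. New rarefactions are split into fronts with $|\sigma|\le\nu$. For $k\ge1$ the outgoing waves satisfy $|\sigma_1|=|\sigma_3|\le C|\delta|$. For every $k$, the jump $\beta$ changes by $O(1)\big((\sigma_1^+)^3+(\sigma_3^+)^3\big)$.

(B) \emph{An acoustic front crosses a stationary one.} It keeps its strength $\sigma$, so the states $q^L,q^R$ at the stationary front become $W_\sigma q^L,W_\sigma q^R$. By \eqref{eq:W}, $\delta$ changes by $O(1)|\sigma|(|\beta|+|\delta|)$, and $\beta$ changes by $O(1)|\sigma|^3(|\beta|+|\delta|)$.

(C) \emph{Two acoustic fronts of different families cross.} They keep their strengths $\sigma,\sigma'$. They leave behind a stationary front of size
\[
 |W_\sigma W_{\sigma'}q-W_{\sigma'}W_\sigma q|\le C|\sigma\sigma'|(\sigma^2+\sigma'^2).
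\]

(D) \emph{Two acoustic fronts of the same family merge.} The outgoing front has strength $\sigma+\sigma'$. They leave behind a stationary front of size
\[
 |W_\sigma W_{\sigma'}q-W_{\sigma+\sigma'}q|\le C|\sigma\sigma'|(|\sigma|+|\sigma'|),
\]
since the last term of \eqref{eq:W} has second derivative $O(|\sigma|)$. Adjacent rarefactions of one family diverge, so rarefaction fronts never grow.

\smallskip
Between two restarts no acoustic front is born. Hence there are finitely many events of types (C) and (D), and then also of type (B). At the time of an event we always refer to the outgoing fronts.

\subsection{A priori bounds}

We use the following quantities.
\begin{itemize}
\item $\mtot$ is the sum of $|\sigma|$ over all acoustic fronts born at the times $t_k$, $k\ge0$.
\item $\cI$ is the sum of all absolute changes of $\beta$, and of the defects $|\delta|$ created in (C) and (D).
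\item $Z(y)=\sup_t(|\beta(t,y)|+|\delta(t,y)|)$ for $y\in\T$.
\item $\mu^t$ is the measure on $\T$ with an atom $|\sigma|$ at each acoustic front at time $t$.
\item $\mu_y$ is the measure on $[0,T]$ with an atom $|\sigma|$ at each event (B) on the line $x=y$.
\end{itemize}
Let $\cI_k(y)$ be the part of $\cI$ produced on $\{y\}\times(t_{k-1},t_k)$. By (B),
\begin{equation}\label{eq:defect}
 |\delta(t,y)|\le CZ(y)\,\mu_y\big((t_{k-1},t_k)\big)+\cI_k(y),\qquad t_{k-1}<t<t_k.
\end{equation}

We shall divide the fronts of each acoustic family into \emph{classes}. A front may change class, but the fronts involved in a merging must belong to the same class. The \emph{mass} $m_j$ of a class is the sum of $|\sigma|$ over the fronts which enter it, by birth or otherwise (any larger number will also do).

Follow each entering front through later interactions, until it vanishes or leaves the class. We call this curve a \emph{thread}, and give it the weight $|\sigma|$ at entry. The absolute strength of a front is at most the total weight of the threads running along it. On $\T$, a thread crosses a vertical line, or a thread of the other family, at most $CT$ times.

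\begin{prop}\label{prop:apriori}
For large $N$, $U^N$ is defined on $[0,T]$ and
\begin{equation}\label{eq:apriori}
 \mtot\le3a,\qquad \sum_{y\in\T}Z(y)\le\frac{C\theta}T,\qquad \TV(U^N(t))+\|U^N(t)-\bar U\|_{L^\infty}\le Ca.
\end{equation}
For every division into classes,
\begin{equation}\label{eq:cubic}
 \cI\le CK\sum_jm_j^3 .
\end{equation}
A subsequence of $U^N$ converges in $C([0,T];L^1)$ to an entropy solution $U$ of \eqref{eq:euler}--\eqref{eq:datum}.
\end{prop}

\begin{proof}
Assume that, up to a given event, the states lie in the fixed ball, $\mtot\le4a$ and $\cI\le\theta/T$. We improve these bounds.

For large $N$ a thread crosses a line at most once between two restarts. So the first term on the right of \eqref{eq:defect} is at most $CaZ(y)$ and can be absorbed. This gives $\sum_yZ(y)\le C(\TV(S_0)+\cI)\le C\theta/T$.

To prove \eqref{eq:cubic}, fix a class. All its fronts have $|\sigma|\le m_j$, so its births contribute at most $Cm_j^3$. Counting crossings of threads, its events (B) contribute at most $Cm_j^3\,T\sum_yZ(y)$. In (C), the terms $|\sigma|^3|\sigma'|$ with $\sigma$ in the class add up to at most $Cm_j^3\,T\mtot\le CKm_j^3$. For (D), let $Q$ be the sum of $|\sigma\sigma'|$ over all pairs of fronts in the class. A merging decreases $Q$ by at least $|\sigma\sigma'|$, and an entering front increases it by at most $m_j|\sigma|$. Hence the sum of $|\sigma\sigma'|$ over mergings is at most $m_j^2$, and (D) contributes at most $Cm_j^3$.

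Taking one class per family, we get $\cI\le CKa^3\le\theta/(2T)$. The initial waves have total strength at most $2a$. Since $\mu_y([0,T])\le CTa$, the right-hand sides of \eqref{eq:defect} sum over $k$ and $y$ to at most $C\theta a$. Therefore
\[
 \mtot\le2a+C\theta a\le3a,\qquad \int\sum_y|\delta(t,y)|\,dt\le Ca\Delta,
\]
and $\TV(U^N(t))\le Ca$. The error in the Rankine--Hugoniot relations is $O(\nu|\sigma|)$ at an acoustic front and $O(|\delta|)$ at a stationary one. Its total integral thus tends to zero as $N\to\infty$. In particular the mean of $U^N(t)$ tends to $\bar U$, which yields the $L^\infty$ bound.

One more event increases $\mtot$ by at most $C\theta/T$ and $\cI$ by at most $Ca^3$, and it produces states within $Ca$ of $\bar U$. So the assumptions persist up to time $T$.

The maps $U^N$ are uniformly Lipschitz in time with values in $L^1$, and Helly's theorem provides a convergent subsequence. The limit is a weak solution by the error bound above. Finally $S^N_t\ge0$, since at fixed $x$ the entropy changes only when a shock passes.
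\end{proof}

Let $t$ be a restart time, so that there are no defects. At any point $x$, let $\sigma_1,\sigma_3$ be the total strengths of the fronts of each family located there. Then
\begin{equation}\label{eq:jumps}
 [w_i^N](t,x)=-\sigma_i+O(a)\,\mu^t(\{x\}),\qquad i=1,3.
\end{equation}

\section{Waves between characteristics}\label{s:cells}

This section shows that the sound waves of $U^N$ are no more concentrated than $X$ allows. We measure their concentration by
\[
 Y:=\max\Big\{\sup_{0\le t\le T}\Ex_\Lambda(\mu^t),\ \sup_{y,\,\Gamma}\Ex_\Lambda(\mu_y|_\Gamma)\Big\},
\]
where $\Gamma\subset[0,T]$ runs over intervals of length at most $1/(4\bar c)$. We also put $\cR:=\theta Y+\cI$. We argue for the third family; the first one is symmetric.

\subsection{Cells and blocks}

Fix $\tau_*\in[T/2,T]$, and let $\tau=\tau_N$ be the first restart time with $\tau\ge\tau_*$. By Helly's theorem we can pass to a subsequence and choose $x_*$ so that the following holds for all integers $M\ge1$ and $j$. The point $x_j=x_*+j/M$ carries no front at time $\tau$, it is a continuity point of $U(\tau_*)$, and $U^N(\tau,x_j)\to U(\tau_*,x_j)$. We fix $M$, and write $o(1)$ for terms which vanish as $N\to\infty$.

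Lift $U^N$ to $x\in\R$, and trace a \emph{path} $\xi_j$ backward from $(\tau,x_j)$. The path moves with the local speed $c$ until it meets a $3$-rarefaction. It follows that front back to its birth, choosing the incoming rarefaction at each merging, and then resumes the speed $c$. Since characteristics run strictly into $3$-shocks, a path never reaches a point from which a $3$-shock issues. Two paths which meet coincide at earlier times. Hence $\xi_{j-1}\le\xi_j$, and $\xi_{j+M}=\xi_j+1$.

The regions $\{\xi_{j-1}(t)<x\le\xi_j(t),\ 0\le t\le\tau\}$ are called \emph{cells}. A front born on a path is assigned to the cell it occupies immediately afterwards.

A $3$-front can change cell in only two ways. It may be a rarefaction which leaves a path. Or it may be a shock absorbed by a rarefaction lying on a path; we then transfer it just before the merging. Between two restarts a path follows at most one rarefaction, and the shocks absorbed by it have total strength at most $\nu$. So the total strength transferred across a path is at most $2\nu N=o(1)$.

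To a cell we associate:
\begin{itemize}
\item its width $\ell(t)$, and the total absolute strength $V(t)$ of the acoustic fronts of both families in it;
\item the sum $n$ of $\sigma$, and the sum $\rho$ of $\sigma^-$, over its $3$-fronts at $t=0$;
\item the sum $J$ of $|\sigma|$ over the $3$-fronts born in it at positive times, or transferred into or out of it;
\item its mass $m=n+2\rho+J$;
\item the increment $[w]$ of $w_3^N(\tau,\cdot)$ across it;
\item the error
\[
 g=J+\frac aT\int_0^\tau V(t)\,dt+aV(\tau)+\theta\Big(m+\frac{\ell(\tau)}T\Big)+\nu .
\]
\end{itemize}
A \emph{block} is a union of at most $M$ consecutive cells. All the quantities above extend to blocks by summation. We write $\lmin$ and $\lmax$ for the minimum and the maximum of the width of a block.

At each time, the signed sum of the $3$-fronts in a block differs from $n$ by at most $J$. By \eqref{eq:jumps},
\begin{equation}\label{eq:top}
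 \big|[w]+n\big|\le Cg.
\end{equation}

\subsection{Spreading}

On a time scale $T$, the $1$-waves would distort the width by a large factor if their signs were ignored. We remove their effect with a weight. Let $\omega=1+\gamma(u-\bar u)/(2\bar c)$, and let $\tilde\ell(t)$ be the integral of $\omega$ over the section of a block at time $t$. Then $\ell/2\le\tilde\ell\le2\ell$.

\begin{lemma}\label{lem:width}
For every block and $0\le t\le t'\le\tau$,
\begin{equation}\label{eq:width}
 \big|\tilde\ell(t')-\tilde\ell(t)+\gamma(t'-t)n\big|\le CTg.
\end{equation}
Consequently,
\begin{gather}
 n\le C\Big(\frac{\ell(0)}T+g\Big),\qquad -n\le C\Big(\frac{\ell(\tau)}T+g\Big),\label{eq:oleinik}\\
 \ell(0)\le C(\lmin+Tn^++Tg),\qquad \ell(\tau)\le C(\lmin+Tn^-+Tg),\label{eq:ends}\\
 \lmax\le C(\lmin+Tm+Tg).\label{eq:max}
\end{gather}
\end{lemma}

\begin{proof}
It is enough to prove \eqref{eq:width} for a cell. The speed of a path is within $C\nu$ of the value of $c$ on either side. So, for a.e.\ $t$,
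\[
 \frac{d\tilde\ell}{dt}=\sum[\omega(c-\lambda)]+O(\nu),
\]
where the sum runs over the fronts in the cell and $\lambda$ is the speed of the front.

A $3$-front has $[c]=-\gamma\sigma+O(a|\sigma|)$ and $c-\lambda=O(a)$. It contributes $-\gamma\sigma+O(a|\sigma|)$.

A $1$-front has $[c]=\gamma\sigma+O(a|\sigma|)$, $[\omega]=-\gamma\sigma/(2\bar c)$ and $c-\lambda=2\bar c+O(a)$. The leading terms cancel, and it contributes $O(a|\sigma|)$.

A stationary front at $y$ contributes $O(Z(y))$, during a time at most $2\lmax/\bar c$. The relevant $y$ lie in an interval of length $CT$. By \eqref{eq:apriori}, the total contribution is $O(\theta\lmax)$.

The left-hand side of \eqref{eq:width} is therefore at most
\[
 C\Big(TJ+a\int_0^\tau V\,dt+\nu T+\theta\lmax\Big).
\]
Take $t'=\tau$, use $|n|+J\le m$ and absorb the last term. We get $\lmax\le C(\ell(\tau)+Tm+a\int V+\nu T)$. Hence $\theta\lmax\le CTg$, and \eqref{eq:width} follows.

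For \eqref{eq:oleinik}, take $t=0$, $t'=\tau$ and use that widths are nonnegative. For \eqref{eq:ends} and \eqref{eq:max}, compare with a time of minimal width.
\end{proof}

\subsection{Reflected waves}

From now on, inequalities refer to a family of disjoint blocks $(B_i)$ contained in $M$ consecutive cells, and we mostly omit the index $i$. The letters $r$ and $\alpha$ denote nonnegative sequences, which may change from line to line, such that
\begin{equation}\label{eq:rem}
 \|r\|_3\le C\cR+o(1),\qquad \|\alpha\|_3\le C\cP(U_0),
\end{equation}
uniformly with respect to the family.

\begin{lemma}\label{lem:source}
We have
\begin{equation}\label{eq:g}
 g\le CK^{-6}\Big(\frac\lmin T+m\Big)+r,\qquad \rho\le2L\ell(0)+\alpha+r.
\end{equation}
\end{lemma}

\begin{proof}
We first estimate $J$. Let $\tilde\mu_y$ be obtained by moving the $\mu_y$-mass of each interval $(t_{k-1},t_k)$ to $t_k$. By (A) and \eqref{eq:defect}, the $3$-wave born at $(t_k,y)$ has absolute strength at most $CZ(y)\tilde\mu_y(\{t_k\})+C\cI_k(y)$. Let $\tilde\mu_{y,i}$ be the measure obtained by multiplying each atom of $\tilde\mu_y$ by the fraction of this wave assigned to $B_i$. Then $\sum_i\tilde\mu_{y,i}\le\tilde\mu_y$, and
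\[
 J_i\le C\sum_yZ(y)\,\tilde\mu_{y,i}([0,T])+r_i .
\]
Here $r$ accounts for the terms $\cI_k(y)$ and for the transfers.

The measure $\tilde\mu_{y,i}$ is carried by the set of times at which $y$ lies between, or on, the two paths bounding $B_i$. These sets are closed intervals with disjoint interiors, of length at most $2\lmax_i/\bar c$. They all lie in one interval of length $2/\bar c$, because $M$ consecutive cells have total width one. By Lemma~\ref{lem:excess} and the definition of $Y$,
\[
 \tilde\mu_{y,i}([0,T])\le C\Lambda\lmax_i+z_i(y),\qquad \|z(y)\|_3\le CY+o(1).
\]
As in the previous proof, the sum of $Z(y)$ over the relevant $y$ is at most $C\theta$. Minkowski's inequality now gives $J\le C\theta\Lambda\lmax+r$.

Lemma~\ref{lem:excess}(a), applied to $\mu^t$, gives $V_i(t)\le\Lambda\lmax_i+z'_i(t)$ with $\|z'(t)\|_3\le3Y$. Since $a\le\theta$, the terms of $g$ containing $V$ obey the same bound as $J$. As $\theta\Lambda=K^{-6}/T$, we obtain $g\le CK^{-6}(\lmax/T+m)+r$. Insert \eqref{eq:max} and absorb $g$ to get the first inequality.

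By \eqref{eq:jumps}, the measure formed by the initial $3$-rarefactions is at most $(\partial_xw_3^N(0))^++Ca\mu^0$. For small $a$ we have $Ca\Lambda\le L$. By Lemma~\ref{lem:excess}(b), the excess of this measure over $2L$ is then at most $\cP(U_0)+CaY+o(1)$. Lemma~\ref{lem:excess}(a) yields the second inequality.
\end{proof}

\subsection{The mass of a block}

The mass $m$ also counts waves which cancel each other before time $\tau$. Nevertheless it is controlled by the net compression, up to the initial excess.

\begin{lemma}\label{lem:mass}
We have
\begin{equation}\label{eq:m1}
 m\le CK\Big(\frac\lmin T+n^++\alpha+r\Big),\qquad
 m\le CK\Big(\frac\lmin T+|[w]|+\alpha+r\Big).
\end{equation}
If $\tau_*=T$, then also
\begin{equation}\label{eq:m2}
 m\le CK^2\Big(\frac\lmin T+\alpha'+r\Big),\qquad\text{where }\|\alpha'\|_3\le CX.
\end{equation}
\end{lemma}

\begin{proof}
Use $m=n+2\rho+J$, the bound on $\rho$ in \eqref{eq:g}, \eqref{eq:ends} and $LT=K/16$. They give
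\[
 m\le CK\Big(\frac\lmin T+n^++g\Big)+\alpha+r.
\]
By \eqref{eq:g} the term $CKg$ can be absorbed, which proves the first inequality. The second follows in the same way, since $n^+\le|[w]|+Cg$ by \eqref{eq:top}.

Let $\tau_*=T$. By the convergence at the points $x_j$, we have $-[w]\le L\ell(T)+\alpha''+r$ with $\|\alpha''\|_3\le\cN(U(T))$. If $n>0$, then \eqref{eq:ends} gives $\ell(T)\le C(\lmin+Tg)$. So in all cases, by \eqref{eq:top},
\[
 n^+\le CK\Big(\frac\lmin T+g\Big)+\alpha''+r.
\]
Insert this in \eqref{eq:m1} and absorb $CK^2g$ by \eqref{eq:g}.
\end{proof}

\subsection{The concentration estimate}

To pass from blocks to arbitrary intervals we use the following observation.

\begin{lemma}\label{lem:cover}
Let $\Gamma\subset[0,\tau]\times\R$ be a half-open horizontal segment of length one, or a vertical segment of length at most $1/(4\bar c)$. Let $I_i\subset\Gamma$ be disjoint intervals. Then there are disjoint, possibly empty, blocks $B_i$ contained in $M$ consecutive cells, such that:
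\begin{enumerate}[(a)]
\item both paths bounding $B_i$ meet $I_i$, and so $\lmin_i\le C|I_i|$;
\item the $3$-fronts which cross $I_i$ and do not belong to $B_i$ have total absolute strength $b_i$, with $\|b\|_3\le C\|(m_j)_{j=1}^M\|_3$, where $m_j$ are the masses of the cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_i$ lie between the first and the last path meeting $I_i$. A path meets $\Gamma$ at most once, and $\xi_j$, $\xi_j+1$ cannot both meet it. This proves the claims about the blocks.

At most two further cells contribute to $b_i$, and at most $M+1$ cells are involved in all. Let $b_{ij}$ be the contribution of the $j$-th cell. In the lifted picture each thread crosses $\Gamma$ at most once. Hence $\sum_ib_{ij}\le m_j$, and so $\sum_ib_{ij}^3\le m_j^3$.
\end{proof}

Take $\tau_*=T$, and let $\cM$ be the $\ell^3$ norm of the masses of the $2M$ cells of both families in one period.

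\begin{prop}\label{prop:Y}
As $N\to\infty$,
\begin{gather*}
 \limsup\cM\le CK^2(X+M^{-2/3}),\\
 \limsup Y\le CK^2X,\qquad \limsup\cR\le CK^{-7}X.
\end{gather*}
\end{prop}

\begin{proof}
A single cell has $\lmin\le1/M$. So \eqref{eq:m2} gives
\[
 \cM\le CK^2(M^{-2/3}+X+\cR)+o(1).
\]
In the setting of Lemma~\ref{lem:cover}, the $3$-fronts crossing $I_i$ have total absolute strength at most
\[
 m(B_i)+b_i\le CK^2\Big(\frac{|I_i|}T+\alpha_i'+r_i\Big)+b_i.
\]
The same holds for the first family. For large $K$ we have $2CK^2/T\le\Lambda$, so the terms proportional to $|I_i|$ do not contribute to the excess. Hence
\[
 Y+\cM\le CK^2(M^{-2/3}+X+\cR)+o(1).
\]
The cells form a division into classes, and $\cM\le\mtot+o(1)\le4a$. By \eqref{eq:cubic}, $\cI\le CK\cM^3\le\theta\cM$ for small $a$. Thus $\cR\le K^{-9}(Y+\cM)$, and the term $CK^2\cR$ can be absorbed. Since $Y$ and $\cR$ do not depend on $M$, we may let $M\to\infty$ in their bounds.
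\end{proof}

\section{Proof of the one-step estimate}\label{s:step}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $U$ be the solution given by Prop.~\ref{prop:apriori}. It satisfies $\TV(U(t))\le Ca$, and so $X\le Ca$.

\smallskip
\emph{Proof of \eqref{eq:S} and \eqref{eq:lip}.} The entropy of $U^N$ jumps only at stationary fronts and at shocks. Hence
\[
 \TV(S^N(t))\le\TV(S_0)+\cI+C\cM^3\le\TV(S_0)+CK\cM^3 .
\]
Let $N\to\infty$ and then $M\to\infty$ to obtain \eqref{eq:S}. At a restart time $t$, the variation of $u^N$ and $p^N$ on an interval $I$ within one period is at most $C\mu^t(I)\le C(\Lambda|I|+Y)$. In the limit this gives \eqref{eq:lip}.

\smallskip
\emph{Proof of \eqref{eq:P}.} Take $\tau_*=T$. By \eqref{eq:top} and \eqref{eq:oleinik}, every cell satisfies $[w]^+\le C(\ell(T)/T+g)$. Sum over the cells of a block, and then apply \eqref{eq:g} and \eqref{eq:m2} to the block:
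\begin{equation}\label{eq:sumplus}
 \sum_{\text{cells of }B}[w]^+\le C\Big(\frac{\ell(T)}T+g\Big)\le C\frac{\ell(T)}T+CK^{-4}\alpha'+r .
\end{equation}
The constant in front of $\ell(T)/T$ does not depend on $K$. So this term is at most $L\ell(T)$ for large $K$.

In the definition of $\cP(U(T))$ it is enough to use disjoint compact intervals $I_i$. For large $M$, the smallest blocks $B_i$ covering them at time $T$ are disjoint, and $\ell_i(T)\to|I_i|$. Let $N\to\infty$ and then $M\to\infty$. The lower limit of the left-hand side of \eqref{eq:sumplus} is at least $(\partial_xw_3(T))^+(I_i)$. By Prop.~\ref{prop:Y}, and by symmetry between the two families,
\[
 \cP(U(T))\le CK^{-4}X+CK^{-7}X\le K^{-3}X.
\]

\smallskip
\emph{Proof of \eqref{eq:A}.} By periodicity, $\TV(w_i)=2(\partial_xw_i)^+(\T)$. Therefore
\[
 \cA(U(T))\le4\big(L+\cP(U(T))\big)\le a/4+CK^{-3}a\le a/2.
\]

\smallskip
\emph{Proof of \eqref{eq:N}.} Take any $\tau_*\in[T/2,T]$, and use the corresponding cells along a further subsequence. For a block, combine the first inequalities in \eqref{eq:oleinik}, \eqref{eq:g} and \eqref{eq:m1}, with $\lmin\le\ell(0)$. After absorbing $CK^{-5}n^+$, we get
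\begin{equation}\label{eq:nplus}
 n^+\le C\frac{\ell(0)}T+\alpha+r.
\end{equation}
For the masses $m_j$ of single cells we use the second inequality in \eqref{eq:m1}. Let $N\to\infty$ and then $M\to\infty$. The sum of $|[w]|^3$ over the cells tends to the sum of the cubed absolute jumps of the $\BV$ function $w_3(\tau_*)$. Hence
\begin{equation}\label{eq:cells}
 \limsup_{M\to\infty}\limsup_{N\to\infty}\|(m_j)\|_3\le CK\big(\cD(U(\tau_*))^{1/3}+\cP(U_0)+K^{-7}X\big).
\end{equation}

In the definition of $\cN(U_0)$ it is enough to use disjoint compact intervals $I_i$ whose endpoints are continuity points of $U_0$. Apply Lemma~\ref{lem:cover} at $t=0$. The initial section of $B_i$ lies in $I_i$. By \eqref{eq:jumps} and \eqref{eq:nplus},
\begin{align*}
 -\partial_xw_3^N(0)(I_i)&\le n(B_i)+b_i+Ca\mu^0(I_i)\\
 &\le\Big(\frac CT+Ca\Lambda\Big)|I_i|+\alpha_i+r_i+b_i .
\end{align*}
The coefficient of $|I_i|$ is at most $L$, and the left-hand side tends to $-\partial_xw_3(0)(I_i)$. By \eqref{eq:rem}, \eqref{eq:cells} and Prop.~\ref{prop:Y},
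\[
 \cN(U_0)\le CK\big(\cD(U(\tau_*))^{1/3}+\cP(U_0)\big)+CK^{-6}X.
\]
For large $K$ this implies \eqref{eq:N}.
\end{proof}

\section{Global existence and extinction of shocks}\label{s:global}

Fix $K\ge3$ as in Theorem~\ref{thm:step}. From now on, constants may depend on it.

\subsection{Summing the steps}

\begin{lemma}\label{lem:entropy}
If $U$ is an entropy solution on $[t,t']$ with mean $\bar U$ and $\TV(U)\le Ca$, then $\int_t^{t'}\cD(U(s))\,ds\le Ca^2$.
\end{lemma}

\begin{proof}
For a.e.\ $s$, each jump of $U(s)$ is an approximate jump point of the $\BV$ function $U$, and it satisfies the Rankine--Hugoniot relations with some speed $\lambda$ (see \cite[Chapters 2 and 4]{Bressan}). If $[u]$ or $[p]$ is nonzero, the jump is acoustic. Then $|\lambda|\ge\bar c/2$ and $(|[u]|+|[p]|)^3\le C|[S]|$, by \eqref{eq:W}. The jump part of the nonnegative measure $S_t$ has mass $\int\sum|\lambda[S]|\,ds$. Therefore
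\[
 \int_t^{t'}\cD(U(s))\,ds\le C\int_\T\big(S(t')-S(t)\big)\,dx.
\]
Expand $S$ around $\bar U$ as a function of the conserved variables. The linear term has zero mean, so $\int_\T S\,dx=\bar S+O(a^2)$ at all times.
\end{proof}

\begin{prop}\label{prop:sum}
Suppose that Theorem~\ref{thm:step} has been applied successively, with the same $a$, on the intervals $[kT,(k+1)T]$ for $k=0,\dots,k_*$. Let $X_k$ be the value of $X$ on the $k$-th interval. Then $\sum_{k\le k_*}X_k^3\le Ca^3$, with $C$ independent of $k_*$.
\end{prop}

\begin{proof}
Put $P_k=\cP(U(kT))$, $N_k=\cN(U(kT))$ and
\[
 d_k=\inf_{T/2\le\tau\le T}\cD(U(kT+\tau))^{1/3}.
\]
Then $X_k=P_k+N_{k+1}$, and by \eqref{eq:P} and \eqref{eq:N}
\[
 P_{k+1}\le K^{-3}X_k,\qquad N_k\le K^2(P_k+d_k)+K^{-3}X_k .
\]
Take $\ell^3$ norms over $0\le k\le k_*$. The first inequality gives $\|P\|_3\le P_0+K^{-3}\|X\|_3$. The second then gives
\[
 \|X\|_3\le(1+K^2)P_0+N_{k_*+1}+K^2\|d\|_3+(K^2+2)K^{-3}\|X\|_3 .
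\]
The last coefficient is less than $1/2$, and $P_0+N_{k_*+1}\le Ca$. By Lemma~\ref{lem:entropy},
\[
 \|d\|_3^3\le\frac2T\int_0^{(k_*+1)T}\cD(U(s))\,ds\le Ca^3.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Assume $\e>0$, and let $\bar U$ be the mean of $U_0$. Put $a_j=2^{-j}C_1\e$, with $C_1$ so large that $\cA(U_0)\le a_0$ and $\TV(S_0)\le K^{-10}a_0/2$. Let
\[
 s=\TV(S_0)+C_2a_0^3,
\]
with $C_2$ fixed below. For small $\e$ we have $s\le K^{-10}a_0$. Let $j_*$ be the largest $j$ with $s\le K^{-10}a_j$.

We apply Theorem~\ref{thm:step} once with each of the sizes $a_0,\dots,a_{j_*-1}$, and then indefinitely with the size $a_{j_*}$. Let us check by induction that this is possible. The mean is conserved, and the condition on $\cA$ holds by \eqref{eq:A}. For the entropy we use \eqref{eq:S}, with $X\le Ca_j$ in the first $j_*$ steps and Prop.~\ref{prop:sum} in the later ones. After any number of steps,
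\[
 \TV(S)\le\TV(S_0)+C\sum_{j\le j_*}a_j^3\le\TV(S_0)+C_2a_0^3=s .
\]
This fixes $C_2$, independently of $j_*$ and of the number of steps. Since $s\le K^{-10}a_{j_*}$, the next step can be taken.

The pieces join continuously in $L^1$ and form a global entropy solution. It satisfies the first two bounds of the theorem. During the step of size $a_j$, $j<j_*$, we have $t\le2K/a_j$, and so $\cA\le Ca_j\le C/t$. Afterwards $\cA\le Ca_{j_*}\le Cs\le C\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
The entropy is bounded and nondecreasing in $t$. So it converges in $L^1$, and the limit is in $\BV$. By Prop.~\ref{prop:sum}, $X_k\to0$ along the steps of size $a_{j_*}\le C\kappa$. The stated limit now follows from \eqref{eq:lip}.

The translates $U(t_n+\cdot)$ are uniformly bounded in $\BV(\T)$, and hence, by the equations, uniformly Lipschitz in time with values in $L^1$. So a subsequence converges to a weak solution on $\R\times\T$. Its entropy is $S_\infty$, and its $u,p$ are uniformly Lipschitz in $x$. The equations $u_t=-p_x$ and $v_t=u_x$ show that $u$ and $v$ are uniformly Lipschitz in $t$. The same is then true of $p=p(v,S_\infty(x))$.
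\end{proof}

\begin{thebibliography}{99}

\bibitem{BM1} E.~Baitenov and S.~Modena, \emph{A local-in-time quadratic functional for scalar conservation laws}, arXiv:2611.30663.

\bibitem{BM2} E.~Baitenov and S.~Modena, \emph{The cost functional for hyperbolic systems of conservation laws}, arXiv:2611.30664.

\bibitem{BCM} S.~Bianchini, R.~M.~Colombo and F.~Monti, \emph{$2\times2$ systems of conservation laws with $L^\infty$ data}, J. Differential Equations 249 (2010).

\bibitem{Bressan} A.~Bressan, \emph{Hyperbolic Systems of Conservation Laws}, Oxford University Press, 2000.

\bibitem{Car} L.~Caravenna, \emph{An entropy based Glimm-type functional}, J. Hyperbolic Differ. Equ. 5 (2008).

\bibitem{Dafermos} C.~M.~Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{Glimm} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).

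\bibitem{GL} J.~Glimm and P.~D.~Lax, \emph{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem. Amer. Math. Soc. 101 (1970).

\bibitem{JMR} J.-L.~Joly, G.~M\'etivier and J.~Rauch, \emph{A nonlinear instability for $3\times3$ systems of conservation laws}, Comm. Math. Phys. 162 (1994).

\bibitem{MR} A.~Majda and R.~Rosales, \emph{Resonantly interacting weakly nonlinear hyperbolic waves I}, Stud. Appl. Math. 71 (1984).

\bibitem{MRS} A.~Majda, R.~Rosales and M.~Schonbek, \emph{A canonical system of integrodifferential equations arising in resonant nonlinear acoustics}, Stud. Appl. Math. 79 (1988).

\bibitem{QX} P.~Qu and Z.~Xin, \emph{Long time existence of entropy solutions to the one-dimensional non-isentropic Euler equations with periodic initial data}, Arch. Ration. Mech. Anal. 216 (2015).

\bibitem{SR} M.~Shefter and R.~Rosales, \emph{Quasiperiodic solutions in weakly nonlinear gas dynamics I}, Stud. Appl. Math. 103 (1999).

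\bibitem{Smoller} J.~Smoller, \emph{Shock Waves and Reaction-Diffusion Equations}, 2nd ed., Springer, 1994.

\bibitem{TY96} B.~Temple and R.~Young, \emph{The large time stability of sound waves}, Comm. Math. Phys. 179 (1996).

\bibitem{TY23} B.~Temple and R.~Young, \emph{The nonlinear theory of sound}, preprint, 2023.

\bibitem{Wagner} D.~H.~Wagner, \emph{Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions}, J. Differential Equations 68 (1987).

\end{thebibliography}

\end{document}
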